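# Ferromagnetism of two-orbital fermions in a cubic lattice: Proof of long-range order up to the asymptotically exact phase boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-orbital Hubbard model on the simple cubic lattice has ferromagnetic long-range order at nonzero temperature and non-integer filling. Both orbitals have the same nearest-neighbor hopping, all interactions are finite and on-site, and Hund's coupling is of Ising type or has any easy-axis anisotropy. The result holds at strong coupling and small hole doping. In this limit it covers the whole homogeneous ferromagnetic phase: nearly saturated order is present once the Fermi pressure of the holes exceeds the pressure of an Ising antiferromagnet by any fixed factor larger than one. We show that this criterion is asymptotically sharp and obtain the entropy in the adjacent region of phase separation.

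## I. Introduction

Alkaline-earth-like atoms in optical lattices carry both a nuclear spin and a long-lived orbital label. They therefore give access to the two-orbital Hubbard model [1, 2], a standard setting for ferromagnetism by double exchange [3]. Whether this model orders at a temperature $T>0$, and where the ordered phase ends, has mainly been studied with approximate methods.

Held and Vollhardt found a ferromagnetic (FM) phase within dynamical mean-field theory (DMFT) [4]. Cichy and Sotnikov applied DMFT to the cubic lattice, with Ising-type Hund's coupling and interactions suited to ytterbium [5]. They obtained FM order over a broad range of fillings, phase separation near half filling, and a Curie temperature that saturates at strong repulsion. Later calculations showed that the spin-flip term can strongly suppress this order [6]. DMFT is not exact in three dimensions, so these results do not establish the phase or its boundary.

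The closest rigorous results concern ground states. Fröhlich and Ueltschi treated a two-band model with one nearly immobile band and nearly Ising-type Hund's coupling [7]. They proved magnetization on mesoscopic scales and left extensive magnetization open. Li, Lieb, and Wu proved full polarization for infinite intra-orbital repulsion and one-dimensional hopping in each orbital [8]. At $T>0$, quantum Pirogov–Sinai theory [9] applies to insulating phases. Recent preprints on the Heisenberg ferromagnet [10] and the half-filled Hubbard model [11] likewise concern systems without doped carriers.

Here we prove FM long-range order in the Gibbs state of the model of Ref. [5], at strong coupling near half filling. The proof reaches the asymptotically exact phase boundary and allows a spin-flip term of any fixed strength below the isotropic one. We know of no earlier proof of order at $T>0$ in this doped model.

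The physical picture is not new. The competition of carrier motion with superexchange or spin entropy underlies the theory of magnetic polarons and phase separation [12–15]. The kinetic cost of a domain wall was bounded rigorously by Freericks, Lieb, and Ueltschi [16]. Our contribution is to turn these energy balances into a Peierls estimate for interacting fermions with no gap to charge excitations.

Section II defines the model, and Sec. III develops the estimates. Long-range order and the sharpness of its boundary are proved in Sec. IV A. Section IV B treats the entropy, and Sec. V states what remains open.

## II. System and Model

On a periodic cubic lattice $\Lambda$, consider

$$
\begin{aligned}
H={}&-t\sum_{\langle xy\rangle\alpha\sigma}(c^\dagger_{x\alpha\sigma}c_{y\alpha\sigma}+\mathrm{H.c.})
+U\sum_{x\alpha}n_{x\alpha\uparrow}n_{x\alpha\downarrow}
+\sum_{x\sigma\sigma'}(V-\delta_{\sigma\sigma'}V_{ex})\,n_{xe\sigma}n_{xg\sigma'}\\
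&+\lambda V_{ex}\sum_{x,\sigma\ne\sigma'}c^\dagger_{xg\sigma}c^\dagger_{xe\sigma'}c_{xg\sigma'}c_{xe\sigma}-\mu\sum_xn_x .
\end{aligned}\tag{1}
$$

Here $\alpha=g,e$ is the orbital, $\sigma=\uparrow,\downarrow$ is the spin, and $n_x$ is the total occupation of site $x$. The calculations of Ref. [5] have $\lambda=0$. We set $t=k_B=1$ and define

$$
u=V-V_{ex},\qquad \Delta=\min\{u,\;U-u,\;(1-|\lambda|)V_{ex}\},\qquad J=\frac{4}{U+V_{ex}} .\tag{2}
$$

Throughout, $\lambda$ and the ratios of the positive couplings $U,V,V_{ex}$ are fixed so that $\Delta>0$. The ratios $12:22:21$ of Ref. [5] qualify for every $|\lambda|<1$. The overall interaction strength is measured by $1/J$.

Write $\mu=u+6-k^2$, where $k>0$ will be the Fermi momentum of the holes. After dropping a constant,

$$
H=\sum_xD_x+\sum_{\langle xy\rangle}K_{xy}+(6-k^2)\sum_x(2-n_x).\tag{3}
$$

Here $K_{xy}$ is the hopping term, and $D_x$ is the on-site interaction minus $u(n_x-1)$. Its spectrum is as follows.

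| State of the site | $D_x$ |
|---|---|
| one particle, or two with equal spin | $0$ |
| empty | $u$ |
| two in the same orbital | $U-u$ |
| two with opposite spins in different orbitals | $(1\pm\lambda)V_{ex}$ |
| three particles | $U+V_{ex}$ |
| four particles | $2(U+V_{ex})+u$ |

Let $P_x$ project onto the six states with $D_x=0$, so that $D_x\ge\Delta(1-P_x)$. Each of these states has a spin direction $\sigma_x=\pm1$. We call a singly occupied site a *hole*, denote its projector by $N_x$, and put $N_A=\sum_{x\in A}N_x$.

The local magnetization is $m_x=\frac12\sum_\alpha(n_{x\alpha\uparrow}-n_{x\alpha\downarrow})\in[-1,1]$. Its average over a set $B$ is $m_B$. With $H$ as in Eq. (3), the pressure and the spontaneous magnetization are

$$
p(h)=\lim_{\Lambda}\frac{T}{|\Lambda|}\ln\operatorname{Tr}e^{-(H-h\sum_xm_x)/T},\qquad M_0=\partial_hp(0^+).
$$

Two reference pressures determine the phase diagram:

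$$
p_F(k)=\frac{2k^5}{15\pi^2},\qquad
p_I(h)=\lim_\Lambda\frac{T}{|\Lambda|}\ln\sum_{\{\sigma_x\}}\exp\Big[\frac JT\sum_{\langle xy\rangle}\mathbf 1_{\sigma_x\ne\sigma_y}+\frac hT\sum_x\sigma_x\Big].\tag{4}
$$

The first belongs to a free two-component Fermi gas at zero temperature. The second belongs to the classical Ising antiferromagnet. We write $p_I=p_I(0)$ and note that $p_I\ge\max\{T\ln2,\,3J\}$. The regime of interest is

$$
k\to0,\qquad T,\,J\le C_0k^5,\tag{5}
$$

with $C_0$ fixed. In this regime $1/\Delta=O(k^5)$.

## III. Method

We assume Eq. (5). Positive constants $c,C$ may depend on $C_0$, $\lambda$, the interaction ratios, and the number $\varepsilon$ of Sec. IV. They depend on nothing else. We first take $k$ small and then $\Lambda$ large. Distances on the lattice are measured in the maximum norm.

Introduce the integers

$$
L=2\lceil\ln^2(1/k)\rceil,\quad b=L^{20},\quad a=b\lceil1/(kb)\rceil,\quad w=L^8a,\quad \ell=L^{10}a .\tag{6}
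$$

Then $1\le ka\le2$. Powers of $L$ grow more slowly than any power of $1/k$, while $e^{-L}$ is smaller than any power of $k$. We take the side of $\Lambda$ to be a multiple of $\ell$. We divide $\Lambda$ into cubic *blocks* of side $\ell$, and the blocks into *cells* of side $b$. The letter $A$ denotes a union of blocks.

For a density matrix $\omega$, let $F(\omega)=\omega(H)-TS(\omega)$. The Gibbs state $\rho$ attains the minimum $F_0$, and we put $\Phi(\omega)=F(\omega)-F_0\ge0$.

A state is *symmetric* if it commutes with the parities of the total numbers of $\uparrow$ and of $\downarrow$ particles. A *penalty* on $A$ is a nonnegative function $Y$ of the commuting operators $m_x$, $x\in A$, that changes by at most $Ck^5$ when one $m_x$ changes.

### A. From free-energy costs to probabilities

The first lemma is a variant of the energy–entropy balance inequality [17] with an exponential weight. Exponential tilting is also used for tail bounds in Ref. [11]. A related Peierls argument for gapless magnets appears in Ref. [18].

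**Lemma 1.** *Let $Y$ be a penalty on $A$. If $\Phi(\omega)+\omega(Y)\ge E$ for all symmetric states, then in the Gibbs state*

$$
\operatorname{Prob}(Y=0)\le\exp\Big[-\frac{E-Ck^{11/2}|A|}{T+k^{9/4}}\Big].\tag{7}
$$

*Proof.* Put $\kappa=k^{-9/4}$, $X=e^{-\kappa Y/2}$, and $z=\rho(X^2)\ge\operatorname{Prob}(Y=0)$. The states

$$\omega=X\rho X/z,\qquad \tilde\omega=\rho^{1/2}X^2\rho^{1/2}/z$$

have the same spectrum, and $\omega$ is symmetric. Since $\tilde\omega\le\rho/z$, operator monotonicity of the logarithm gives

$$\Phi(\tilde\omega)=T\operatorname{Tr}\tilde\omega(\ln\tilde\omega-\ln\rho)\le T\ln(1/z).$$

Because $\rho$ commutes with $H$,

$$
\omega(H)-\tilde\omega(H)=\omega\big(H-\tfrac12XHX^{-1}-\tfrac12X^{-1}HX\big).
$$

The on-site terms commute with $Y$ and cancel. A hopping process that changes $Y$ by $y$ is multiplied by $1-\cosh(\kappa y/2)$. The difference is therefore at most $C\kappa^2k^{10}|A|=Ck^{11/2}|A|$.

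Jensen's inequality gives $1/z=\omega(e^{\kappa Y})\ge e^{\kappa\omega(Y)}$. Adding the bounds yields $E\le(T+1/\kappa)\ln(1/z)+Ck^{11/2}|A|$. ∎

### B. Local strong-coupling reduction

We apply the usual strong-coupling rotation [19] only inside $A$. Its errors are then proportional to $|A|$, however large $\Lambda$ is.

Call a state *$A$-regular* if it is supported in the range of $P_A=\prod_{x\in A}P_x$ and commutes with all $\sigma_x$, $x\in A$. With $P_{xy}=P_xP_y$, define

$$
H_A=\sum_{\langle xy\rangle\subset A}\big(P_{xy}K_{xy}P_{xy}-J\mathbf 1_{\sigma_x\ne\sigma_y}\big)+(6-k^2)N_A+H_{\rm out}.\tag{8}
$$

Here $H_{\rm out}$ contains the terms of Eq. (3) that are not supported inside $A$. Let $F_A(\omega)=\omega(H_A)-TS(\omega)$.

**Lemma 2.** *(a) Every $A$-regular state satisfies*

$$F_0\le F_A(\omega)+C[k^5\omega(N_A)+k^6|A|].$$

*(b) Let $Y$ be a penalty on $A$ and let $\omega$ be symmetric. There is a symmetric $A$-regular state $\bar\omega$ such that $|\bar\omega(N_x)-\omega(N_x)|\le Ck^5$ for all $x$, and*

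$$
F_A(\bar\omega)+\bar\omega(Y)\le F(\omega)+\omega(Y)+C[k^5\bar\omega(N_A)+k^6|A|].
$$

*Proof.* Let $Q_{xy}=1-P_{xy}$, let $K$ be the full hopping operator, and set

$$
W=\sum_{\langle xy\rangle\subset A}\big[(D_x+D_y)^{-1}Q_{xy}K_{xy}P_{xy}-\mathrm{H.c.}\big],\qquad
K'=\sum_{\langle xy\rangle\subset A}\big[Q_{xy}K_{xy}P_{xy}+\mathrm{H.c.}\big].
$$

The terms of $W$ have norm $O(k^5)$ and conserve the number of particles of each spin. Also $[W,\sum_xD_x]=-K'$. Taylor's formula gives, in operator norm,

$$
e^WHe^{-W}=H-K'+[W,K-\tfrac12K']+O(k^{10}|A|).\tag{9}
$$

The commutator is a sum of $O(|A|)$ terms of norm $O(k^5)$, each on at most three sites. At most $Ck|A|$ of them cross the boundary of $A$.

Compress any other term to the range of $P_A$. It conserves the number of holes on its support, so the parts with holes contribute $O(k^5\omega(N_A))$ in total. In the absence of holes, a particle must hop out and back along one bond. This is impossible for parallel spins. For antiparallel spins there are four such processes, each with intermediate energy $U+V_{ex}$. Two hops cannot reverse the spin of a doubly occupied site. The hole-free part is thus $-J\mathbf 1_{\sigma_x\ne\sigma_y}$.

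For states supported in the range of $P_A$, we conclude that

$$
\omega(e^WHe^{-W})=\omega(H_A)+O\big(k^5\omega(N_A)+k^6|A|\big).\tag{10}
$$

Part (a) follows from the variational principle.

For (b), first rotate $\omega$ to $e^W\omega e^{-W}$. This changes the mean of $N_x$ by $O(k^5)$ and that of $Y$ by $O(k^{10}|A|)$. Let $q_x$ be the mean of $1-P_x$ in the rotated state.

At each $x\in A$, apply the channel with Kraus operators $P_x$ and $|g{\uparrow},e{\uparrow}\rangle\langle j|$, where $j$ runs over the ten occupation states outside the range of $P_x$. Its effects on Eq. (9), on $Y$, and on the entropy are as follows.

- The mean of $D_x$ falls by at least $\Delta q_x$.
- The means of $N_x$ and of $P_{xy}K_{xy}P_{xy}$ are unchanged.
- The terms $Q_{xy}K_{xy}Q_{xy}$ inside $A$, the last term of Eq. (3), and $Y$ change by at most $C\sum_xq_x$ in total.
- Any other local term $O$ changes by at most $C\|O\|\sum_x\sqrt{q_x}$, summed over its support in $A$, by the Cauchy–Schwarz inequality. For the $O(k|A|)$ boundary bonds, use $C\sqrt{q_x}\le\Delta q_x/12+O(k^5)$. For the commutator terms, use $k^5\sqrt{q_x}\le q_x+k^{10}$.
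- The entropy falls by at most the Shannon entropy of the Kraus probabilities. This is the Araki–Lieb inequality [20] applied to a dilation of the channel. The cost in free energy at site $x$ is at most $q_x+T\ln(1+10e^{-1/T})$.

Since $\Delta\to\infty$, the first gain absorbs all terms proportional to $q_x$. The remainder is $O(k^6|A|)$.

Now use Eq. (10), and delete the matrix elements between different spin configurations in $A$. This cannot lower the entropy. It preserves the means of $Y$, $N_x$, and $H_A$, because their compressions commute with every $\sigma_x$. All steps preserve symmetry. ∎

### C. Removing and inserting holes

On the range of $P_A$, introduce hole operators by

$$P_xc_{x\alpha\sigma}P_x=(-1)^x\delta_{\sigma,\sigma_x}\tilde f^\dagger_{x\alpha},\qquad \tilde f_{x\alpha}=f_{x\alpha}(1-f^\dagger_{x\bar\alpha}f_{x\bar\alpha}).$$

Here $(-1)^x$ is the sublattice sign and $\bar\alpha$ is the other orbital. The $f_{x\alpha}$ are ordinary fermions, restricted to at most one per site. Then

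$$
P_{xy}K_{xy}P_{xy}=-\mathbf 1_{\sigma_x=\sigma_y}\sum_\alpha(\tilde f^\dagger_{x\alpha}\tilde f_{y\alpha}+\mathrm{H.c.}).
$$

A symmetric $A$-regular state consists of a probability distribution of the spins $\sigma$ in $A$ and conditional states $\omega_\sigma$ of the holes and the exterior. We write $\mathbb E$ for the average over $\sigma$. For fixed $\sigma$, let

$$\gamma_{xy}=\tfrac12\sum_\alpha\omega_\sigma(f^\dagger_{y\alpha}f_{x\alpha}),$$

extended by zero outside $A$. The Pauli principle and the parity of the $\uparrow$ particles give

$$
0\le\gamma\le1,\qquad \gamma_{xy}=0\quad\text{if }\sigma_x\ne\sigma_y.\tag{11}
$$

The hopping and hole-number terms inside $A$ therefore have mean $2\operatorname{Tr}\xi\gamma$. Here $\xi=-\nabla^2-k^2$ has dispersion $\xi(\mathbf p)=\sum_i2(1-\cos p_i)-k^2$.

Let $\xi_\pm\ge0$ be the positive and negative parts of $\xi$, and let $\gamma^0$ project onto $\xi<0$. For large $\Lambda$,

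$$p_0:=2(\xi_-)_{xx}=p_F+O(k^7),\qquad |\gamma^0_{xy}|\le Ck^3.$$

Let $N$ be the mean hole number in $A$ before a modification, conditional on $\sigma$ when $\sigma$ is fixed. We use $\mathcal E$ for any error satisfying

$$
|\mathcal E|\le CL^{-16}\big(k^2N+k^5|A|\big).\tag{12}
$$

The errors in Lemma 2 are of this type.

**Mixing with a reservoir.** Choose angles $\varphi_x\in[0,\pi/2]$ that vanish outside $A$ and next to its complement. Put $\chi=\cos\varphi$ and $\eta=\sin\varphi$. Add reservoir fermions $v_{x\alpha}$ and apply the rotation $f_{x\alpha}\mapsto\chi_xf_{x\alpha}+\eta_xv_{x\alpha}$. Discard the reservoir. Finally, test each site for two holes and remove both if they are present.

This channel leaves the mean of $H_{\rm out}$ unchanged. For an empty reservoir it gives $\gamma\mapsto\chi\gamma\chi$. For a reservoir with the Fermi sea $\gamma^0$ in each orbital, it gives

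$$
\gamma_{xy}\mapsto(\chi\gamma\chi+\eta\gamma^0\eta)_{xy}+O\big(k^3(\gamma_{xx}+\gamma_{yy})+k^6\big).\tag{13}
$$

To check the error, note that pair removal replaces $f^\dagger_{y\alpha}f_{x\alpha}$ by $\tilde f^\dagger_{y\alpha}\tilde f_{x\alpha}$. The difference consists of normal-ordered monomials of degree four or six. Each contains $f_{zg}f_{ze}$ or its adjoint for some $z\in\{x,y\}$. After the rotation, the terms without reservoir operators vanish, since the original state has no site with two holes. Terms with one reservoir contraction are $O(k^3(\gamma_{xx}+\gamma_{yy}))$, and those with more are $O(k^6)$.

Subadditivity and the Araki–Lieb inequality bound the entropy loss by the sum of the entropies of the holes in $A$ before and after the channel. These inequalities apply because the states have even fermion parity as operators. The Gibbs variational principle gives

$$
TS_{\rm holes}\le k^3N+2T|A|e^{-k^3/T}.\tag{14}
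$$

The final hole number is at most $N+Ck^3|A|$, so the entropy cost is an $\mathcal E$.

Energy changes follow from the localization identity

$$
\operatorname{Tr}\xi\gamma=\operatorname{Tr}\xi\chi\gamma\chi+\operatorname{Tr}\xi\eta\gamma\eta-2\sum_{\langle xy\rangle}[1-\cos(\varphi_x-\varphi_y)]\operatorname{Re}\gamma_{xy},\tag{15}
$$

together with $2|\gamma_{xy}|\le\gamma_{xx}+\gamma_{yy}$.

**Draining.** Let $z_x\ge0$ change by at most one along each bond. On a set $\Omega\subset A$, use an empty reservoir with

$$
\varphi_x=\frac\pi2\,\frac{(e^{-kz_x}-e^{-k\ell/2})_+}{1-e^{-k\ell/2}},\tag{16}
$$

and put $\varphi=0$ elsewhere. Assume that $\gamma_{xy}=0$ on every bond that leaves $\Omega$ from a site with $\varphi_x\neq0$.

On the bonds that contribute to Eq. (15), $|\varphi_x-\varphi_y|\le Ck(\eta_x+e^{-k\ell/2})$. Moreover, $0\le\eta\gamma\eta\le\eta^2$ implies the Berezin–Li–Yau bound [21]

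$$\operatorname{Tr}(\xi-C'k^2)\eta\gamma\eta\ge-\operatorname{Tr}(\xi-C'k^2)_-\eta^2\ge-Ck^5\sum_x\eta_x^2$$

for each fixed $C'$. Consequently,

$$
\operatorname{Tr}\xi(\gamma-\chi\gamma\chi)\ge k^2\operatorname{Tr}\eta\gamma\eta-Ck^5\sum_x\eta_x^2-Ck^6|A|.\tag{17}
$$

**Lemma 3.** *Every symmetric state satisfies $k^2\omega(N_A)\le\Phi(\omega)+Ck^5|A|$.*

*Proof.* Enlarge $A$ by one layer of blocks to $A'$, and apply Lemma 2(b) on $A'$ with $Y=0$. Drain with $\Omega=A'$ and $z_x=\operatorname{dist}(x,A)$. Since $\eta=1$ on $A$, Eq. (17) shows that the energy falls by at least $k^2\omega(N_A)-Ck^5|A|$. The entropy cost is at most $2T|A'|\ln3$, and the errors of Lemma 2 are $O(k^5|A|)$. Lemma 2(a) completes the proof. ∎

### D. Cost of spin disorder

Call a cell *mixed* if it contains both spin directions. Let $\mathcal M$ be the union of the mixed cells. The next lemma gives a volume cost with the sharp constant and a surface cost. The latter is a localized, coarse-grained counterpart of the bound in Ref. [16].

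**Lemma 4.** *Let $\gamma$ obey Eq. (11), let $0\le\eta\le1$ be supported in $A$, and put*

$$\mathcal R=2\operatorname{Tr}\xi\eta\gamma\eta+p_0\sum_x\eta_x^2 .$$

*(a) With $N=2\operatorname{Tr}\gamma$, we have $\mathcal R\ge p_0\sum_{x\in\mathcal M}\eta_x^2-\mathcal E$.*

*(b) Consider a list of $j$ cubes of side $\ell$, covering no site more than seven times. Suppose that on each cube $\eta=1$ and the average of $\sigma_x$ has modulus at most $1-L^{-6}/2$. Then $\mathcal R\ge ck^2L^{16}j-Ck^6|A|$.*

*Proof of (a).* Let $G=\eta\gamma\eta$. The claim is immediate if $\operatorname{Tr}\xi G\ge0$. We may therefore assume $\operatorname{Tr}(-\nabla^2)G\le k^2\operatorname{Tr}\gamma$.

By Eq. (11), $G$ is a sum of terms $|\psi\rangle\langle\psi|$ with each $\psi$ supported on one spin direction. Such a $\psi$ vanishes somewhere in every mixed cell. Joining each site of the cell to that zero by at most $3b$ bonds gives

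$$\sum_{\rm cell}|\psi|^2\le3b^4\sum_{\rm cell}|\nabla\psi|^2.$$

Hence $\operatorname{Tr}\mathbf 1_{\mathcal M}G\le3b^4k^2\operatorname{Tr}\gamma$.

Insert $1=\mathbf 1_{\mathcal M^c}+\mathbf 1_{\mathcal M}$ between the factors of the Hilbert–Schmidt norm $\|\xi_-^{1/2}G^{1/2}\|_2$. Using $G\le\eta^2$ and $\xi_-\le k^2$, we find

$$
-\operatorname{Tr}\xi G\le\operatorname{Tr}\xi_-G\le(1+k)\frac{p_0}2\sum_{x\notin\mathcal M}\eta_x^2+(1+k^{-1})k^2\operatorname{Tr}\mathbf 1_{\mathcal M}G .
$$

This proves (a), with error $O(k^6|A|+b^4k^3N)$.

*Proof of (b).* Let $g$ be $\eta$ restricted to the sites of one spin direction. Now put $G=g\gamma g$ and $G'=g(1-\gamma)g$. Then $\mathcal R/2$ is the sum, over the two directions, of the nonnegative quantities $\operatorname{Tr}\xi_+G+\operatorname{Tr}\xi_-G'$. We keep one direction.

For $E>0$, let $\Pi_\pm$ project onto $\pm\xi>E$. Since $G+G'=g^2$ and $0\le G,G'\le1$,

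$$
\|\Pi_+g^2\Pi_-\|_2^2\le2\operatorname{Tr}\Pi_+G+2\operatorname{Tr}\Pi_-G'.
$$

Integrating over $E$, and denoting the unitary Fourier transform by a hat, gives

$$
\mathcal R\ge\sum_{\mathbf q}\nu(\mathbf q)\,|\widehat{g^2}(\mathbf q)|^2,\qquad
\nu(\mathbf q)=\frac1{|\Lambda|}\sum_{\mathbf p}\min\{\xi_-(\mathbf p),\xi_+(\mathbf p+\mathbf q)\}.
$$

We claim that, for $\mathbf q\in[-\pi,\pi]^3$ with Euclidean length $q$,

$$
\nu(\mathbf q)\ge ck^5\min\{1,q^2/k^2\}-k^6.\tag{18}
$$

For large $\Lambda$, replacing the sum by an integral costs at most $k^6$, uniformly in $\mathbf q$. If $q\ge4k$, the integrand is at least $ck^2$ on $|\mathbf p|\le k/2$.

If $q<4k$, restrict to momenta within an angle $\pi/3$ of $\mathbf q$ for which $kq/100\le-\xi(\mathbf p)\le kq/50$. This region has volume at least $ck^2q$. On it,

$$\xi(\mathbf p+\mathbf q)-\xi(\mathbf p)=2\mathbf p\cdot\mathbf q+q^2+O(k^3q)\ge kq/2,$$

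so the integrand is at least $kq/100$. This proves Eq. (18).

For a shift $y$ of length less than $2a$, we have $|e^{i\mathbf q\cdot y}-1|^2\le C\min\{1,q^2/k^2\}$. Parseval's identity, averaged over these shifts, gives

$$
\mathcal R+Ck^6|A|\ge ck^5a^{-3}\mathcal N.\tag{19}
$$

Here $\mathcal N$ counts pairs of sites at distance less than $2a$ that have opposite spins and $\eta=1$.

Divide one of the listed cubes into $L^{30}$ subcubes of side $a$. Each spin direction occupies at least $L^{24}a^3/4$ sites of the cube. If at least $L^{24}a^3/8$ sites disagree with the majority in their subcube, the cube contains at least $L^{24}a^6/16$ counted pairs.

Otherwise, each direction is the majority in at least $L^{24}/8$ subcubes. A set of $s$ vertices filling at most half of a cubic grid has at least $s^{2/3}$ edges to its complement [22]. There are thus at least $L^{16}/4$ adjacent pairs of subcubes with opposite majorities. Each contributes at least $a^6/4$ counted pairs.

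In both cases the cube contributes at least $ca^6L^{16}$. Hence $\mathcal N\ge cja^6L^{16}$, and Eq. (19) proves (b). ∎

We also need an upper bound on the free energy gained from disorder. For $R\subset A$, let $R^+$ be the union of the cells meeting $R$. Let $I_R$ count the antiparallel bonds in $A$ that touch $R$, and let $S(\sigma_R)$ be the Shannon entropy of the spins in $R$.

**Lemma 5.** *For every distribution of the spins,*

$$
J\,\mathbb EI_R+TS(\sigma_R)+h\,\mathbb E\sum_{x\in R^+}\sigma_x\le p_I(h)\,\mathbb E|R^+\cap\mathcal M|+|h|\,\mathbb E|R^+\setminus\mathcal M|+Ck^5|A|/b .
$$

*Proof.* Bonds between cells contribute at most $3J|A|/b$. By subadditivity of the entropy, it remains to treat single cells.

Specifying whether a cell is all up, all down, or mixed takes entropy at most $\ln3$. An unmixed cell contributes at most $|h|b^3$ in addition. Conditional on a mixed cell, the Gibbs variational principle bounds the contribution by $T\ln Z_b$. Here $Z_b$ is the partition function in Eq. (4) for a cell with free boundaries. Adding bonds increases that partition function, so $T\ln Z_b\le b^3p_I(h)$. ∎

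## IV. Results

### A. Magnetic properties

**Theorem 1 (long-range order).** *Fix $\lambda$ and the ratios $U:V:V_{ex}$ with $\Delta>0$, and fix $\varepsilon>0$. There is $k_0>0$ with the following property. For $0<k<k_0$, and for every $T>0$ and interaction strength satisfying*

$$
p_F(k)\ge(1+\varepsilon)\,p_I,\tag{20}
$$

*the zero-field Gibbs states of Eq. (1) obey*

$$
M_0^2\;\ge\;\liminf_{\Lambda}\,\langle m_\Lambda^2\rangle\;\ge\;1-[\ln(1/k)]^{-12}.\tag{21}
$$

*The limit is along tori whose side is a multiple of $\ell$.*

*Proof.* Equation (20) implies $T,J\le k^5$, so Sec. III applies.

**Step 1: Contours.** Given the values of all $m_x$, let $s_B$ be the sign of $m_B$ for each block, with sign $+1$ at zero. Put $s_x=s_B$ for $x\in B$. A *wall* is a face between blocks of opposite sign. A block is *bad* if it has a wall or if $|m_B|\le1-L^{-6}$.

Link two bad blocks when their distance in the block lattice is at most three. Let $n_\Lambda$ be the number of blocks along a side of $\Lambda$. A linked cluster is *small* if it has at most $n_\Lambda/10$ blocks. Each small cluster is a contour. The union of all other clusters, if nonempty, is one further contour, called *large*. We write $|\Gamma|$ for the number of blocks in a contour $\Gamma$.

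For every contour there is a function $\tau_x=\pm1$ on $\Lambda$ that changes sign exactly across its walls. To see this, note that each elementary square of the block lattice crosses an even number of walls, all in one cluster. A small cluster fits in a cube of side $3|\Gamma|$ blocks, which the three basic loops of the torus can avoid. Every closed path therefore crosses its walls an even number of times. Thus $\tau$ exists, and we may take $\tau=1$ outside that cube. For the large contour, take the product of $s$ with the functions $\tau$ of all small contours.

Let $A_0$ be the union of the blocks of $\Gamma$, and put

$$d(x)=\operatorname{dist}(x,A_0),\qquad A=\{x:d(x)\le3\ell\}.$$

The blocks of $A\setminus A_0$ are not bad. Hence $\tau_x\tau_y=s_xs_y$ on bonds in $A$, and $\tau_x=\tau_y$ on all bonds not inside $A_0$. Also,

$$
k^5|A|\le Ck^2L^{30}|\Gamma|.\tag{22}
$$

To each $B\in\Gamma$ we assign a cube $\hat B\subset A_0$ of side $\ell$ with $|m_{\hat B}|\le1-L^{-6}$. Take $B$ itself or a neighbor across a wall, if one of them qualifies. Otherwise take the cube halfway between $B$ and such a neighbor. These cubes cover no site more than seven times.

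A *labeled contour* consists of $\Gamma$, these cubes, and the signs of the blocks in $A$. Fix one, so that $s$ and $\tau$ are now fixed functions. Its occurrence implies $Y=0$ for the penalty $Y=Y_1+Y_2$, where

$$
Y_1=k^5\ell^3\sum_{B\in\Gamma}\big(|m_{\hat B}|-1+L^{-6}\big)_+,\qquad
Y_2=k^5\ell^3\sum_{B\subset A\setminus A_0}\big(1-L^{-6}-s_Bm_B\big)_+ .
$$

We will show that every symmetric state satisfies

$$
\Phi(\omega)+\omega(Y)\ge ck^2L^{16}|\Gamma|.\tag{23}
$$

**Step 2: Erasing the contour.** Replace $\omega$ by the state $\bar\omega$ of Lemma 2(b). On its support, $m_x=\sigma_x(1-N_x/2)$. Thus $\bar\omega(Y)=\mathbb EY(\sigma)+\mathcal E$, where $Y(\sigma)$ is obtained by replacing $m_x$ with $\sigma_x$.

Choose an integer $r\in[\ell,2\ell]$ and let $R=\{x:d(x)\le r\}$. For each $\sigma$, perform four operations.

1. Drain as in Eq. (16), with $\Omega=\{x\in A:\sigma_x\ne s_x\}$ and $z_x=|d(x)-r|$. Call the angles $\varphi^{(1)}$ and the resulting one-body matrix $\gamma^{(1)}$.
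2. Mix with the Fermi sea, using $\varphi_x=\frac\pi2\min\{1,(r-d(x))_+/w\}$. From now on, $\chi$ and $\eta$ refer to these angles.
3. Set $\sigma_x=s_x$ on $R$, leaving the holes unchanged.
4. Exchange $\uparrow$ and $\downarrow$ at every site of $\Lambda$ with $\tau_x=-1$.

The first operation acts only where $\ell/2<d<5\ell/2$. There $s$ is constant along bonds, so Eq. (11) supplies the assumption needed for Eq. (17).

The result is an $A$-regular state $\omega_r$. The mean of $H_{\rm out}$ is unchanged, because $\tau$ is constant on the support of each of its terms.

We next check that

$$\gamma^{(2)}=\chi\gamma^{(1)}\chi+\eta\gamma^0\eta$$

vanishes on every bond in $A$ whose final spins are antiparallel. Exactly one end of such a bond, say $y$, lies in $\Omega\setminus R$. Then $\eta_y=0$ and $s_x=s_y$. If the other end $x$ is not in $\Omega$, the original spins were antiparallel, so $\gamma_{xy}=0$. If $x\in\Omega\cap R$, then $d(x)=r$, and the first operation removed all holes at $x$.

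By Eq. (13), the final hole energy is therefore $2\operatorname{Tr}\xi\gamma^{(2)}+\mathcal E$.

**Step 3: The gain in free energy.** The angles in the second operation change by $O(1/w)$ along a bond, and $w^{-2}\le k^2L^{-16}$. Their localization error in Eq. (15) is thus an $\mathcal E$. Similarly,

$$
2\operatorname{Tr}\xi\eta\gamma^0\eta=-p_0\sum_x\eta_x^2+2\sum_{\langle xy\rangle}(\eta_x-\eta_y)^2\gamma^0_{xy}=-p_0\sum_x\eta_x^2+\mathcal E .
$$

It follows that $2\operatorname{Tr}\xi(\gamma^{(1)}-\gamma^{(2)})=\mathcal R+\mathcal E$, where $\mathcal R$ is defined as in Lemma 4 with the matrix $\gamma^{(1)}$.

The superexchange energy rises by at most $JI_R$. The entropy of the spin distribution falls by at most $S(\sigma_R)$. Merging conditional states with the same final spins cannot lower their average entropy. Equations (14) and (17), together with Lemma 5, now give

$$
F_A(\bar\omega)-F_A(\omega_r)\ge\mathbb E\Big[\mathcal R-p_I|R^+\cap\mathcal M|-Ck^5\sum_x\sin^2\varphi^{(1)}_x\Big]-\mathcal E.\tag{24}
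$$

For a particular $r$, the two negative terms might dominate. We therefore average Eq. (24) over $r\in[\ell,2\ell]$, independently of $\sigma$, with

$$
\Pr(r\ge\ell+j)=e^{-j/(Lw)},\qquad j=0,\dots,\ell.
$$

An overline denotes this average. Each value of $r$ has probability at most $1/(Lw)$. Since $b\le w$ and $\ell=L^2w$, every integer $d$ satisfies

$$
\Pr(r\ge d-b)\le e^{2/L}\big[\Pr(r\ge d+w)+e^{-L}\big].\tag{25}
$$

*Volume terms.* Sites of $R^+$ have $d\le r+b$, whereas $\eta=1$ wherever $d\le r-w$. Equation (25) gives

$$\overline{|R^+\cap\mathcal M|}\le e^{2/L}\Big[\sum_{x\in\mathcal M}\overline{\eta_x^2}+e^{-L}|A|\Big].$$

Put $\theta=\varepsilon/(2+2\varepsilon)$. By Eq. (20), $(1-\theta)p_0\ge e^{2/L}p_I$ for small $k$. Lemma 4(a) then yields

$$
(1-\theta)\overline{\mathcal R}-p_I\overline{|R^+\cap\mathcal M|}\ge-\mathcal E.\tag{26}
$$

*Surface term.* We have $\eta=1$ on $A_0$. Each cube $\hat B$ either meets the condition of Lemma 4(b) or contributes at least $k^2L^{24}/2$ to $Y_1(\sigma)$. Therefore

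$$
\theta\mathcal R+Y_1(\sigma)\ge ck^2L^{16}|\Gamma|-\mathcal E.\tag{27}
$$

*Cost of draining.* The profile (16) gives $\overline{\sin^2\varphi^{(1)}_x}\le C/(kLw)\le CL^{-9}$, and it vanishes outside $\Omega\setminus A_0$. By the definition of $Y_2$,

$$k^5|\Omega\setminus A_0|\le k^5L^{-6}|A|+Y_2(\sigma).$$

Using Eq. (22), we obtain

$$
Ck^5\sum_x\overline{\sin^2\varphi^{(1)}_x}\le C'k^2L^{15}|\Gamma|+Y_2(\sigma).\tag{28}
$$

Insert Eqs. (26)–(28) into the average of Eq. (24), and apply Lemma 2(a) to each $\omega_r$. Bound $N$ in Eq. (12) by Lemma 3 and Lemma 2(b). The result is

$$
\Phi(\omega)+\omega(Y)\ge k^2\big(cL^{16}-CL^{15}-CL^{14}\big)|\Gamma|-CL^{-16}\Phi(\omega).
$$

For small $k$, this proves Eq. (23).

**Step 4: The Peierls sum.** By Eq. (22), $k^{11/2}|A|\le Ck^{5/2}L^{30}|\Gamma|$. Lemma 1 therefore shows that a given labeled contour has probability at most $\exp(-k^{-1/4}|\Gamma|)$.

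At most $C^n$ labeled clusters of size $n$ contain a given block. There are also at most $C^n$ labeled large contours of size $n$. Indeed, such a contour has at most $10n/n_\Lambda$ clusters, and each has at most $n_\Lambda^3$ possible positions.

Fix two blocks $B,B'$. Suppose there is no large contour, and no small contour $\Gamma$ within block distance $3|\Gamma|$ of either block. Then neither block is bad. The product of $s$ with all the functions $\tau$ is constant, so $s_B=s_{B'}$. The supposition fails with probability at most

$$
\sum_{n\ge1}n^3C^ne^{-nk^{-1/4}}\le C'e^{-k^{-1/4}}.
$$

Hence $\langle m_Bm_{B'}\rangle\ge1-3L^{-6}$, uniformly in the two blocks and in large $\Lambda$. Averaging over $B,B'$ proves the second inequality in Eq. (21).

The first is Griffiths' argument [23]. If $0<z<\liminf_\Lambda\langle m_\Lambda^2\rangle^{1/2}$, spin-reversal symmetry keeps $\operatorname{Prob}(m_\Lambda\ge z)$ bounded away from zero. Since $m_\Lambda$ commutes with $H$, we get $p(h)-p(0)\ge hz$ for all $h>0$. ∎

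It remains to show that the ordered state has non-integer filling and that the threshold in Eq. (20) cannot be lowered. Let $\delta=2-n$ be the doping, where $n$ is the mean filling. It is the derivative of the convex function $p(0)$ with respect to $k^2$. At a kink, $\delta$ may denote any value between the one-sided derivatives.

**Theorem 2 (sharpness).** *In the regime (5), with $|h|\le C_0k^5$,*

$$
p(h)=\max\{p_F(k)+|h|,\;p_I(h)\}+O(k^5L^{-16}).\tag{29}
$$

*At $h=0$, for fixed $\varepsilon>0$ and $k\to0$:*

*(i) if $p_F\ge(1+\varepsilon)p_I$, then $\delta=[1+o(1)]\,k^3/(3\pi^2)$;*

*(ii) if $p_F\le(1-\varepsilon)p_I$, then $\delta=o(k^3)$ and $M_0\to0$.*

*Proof.* Take $A=\Lambda$. Since $W$ commutes with $\sum_xm_x$, Lemma 2(a) also holds with the field included. We use two trial states. The first is the Ising Gibbs state without holes. The second has all spins aligned with the field and holes inserted by Eq. (13) with $\varphi=\pi/2$. These give the lower bound in Eq. (29).

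For the upper bound, let $\omega$ be the Gibbs state in the field. It is symmetric and has $\Phi(\omega)\le2|h||\Lambda|$. Lemma 3 gives $N\le Ck^3|\Lambda|$, so $\mathcal E=O(k^5L^{-16}|\Lambda|)$.

Apply Lemma 2(b) with $Y=\sum_x(|h|-hm_x)$. Then use Eq. (14), Lemma 4(a) with $\eta=1$, and Lemma 5 with $R=\Lambda$. This gives

$$
F(\omega)-h\sum_x\omega(m_x)\ge-(p_0+|h|)\,\mathbb E|\Lambda\setminus\mathcal M|-p_I(h)\,\mathbb E|\mathcal M|-\mathcal E,
$$

which completes Eq. (29).

For the remaining claims, pass to a subsequence on which $T/k^5$ and $J/k^5$ converge. The function $p_I$ is continuous and homogeneous of degree one in $(T,J,h)$. The rescaled pressures therefore converge. By convexity, their one-sided derivatives converge wherever the limit is differentiable. This proves both statements about $\delta$.

For $M_0$ in case (ii), we must show that the limiting Ising pressure has zero slope at $h=0$. If the rescaled $J$ tends to zero, the rescaled $T$ does not, and the limit has the form $T\ln[2\cosh(h/T)]$.

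Otherwise we use Gaussian domination [24]. It states that, on an even torus and for $\beta'>0$,

$$
\sum_{\{\zeta_x=\pm1\}}\exp\Big[-\beta'\sum_{\langle xy\rangle}(\zeta_x-\zeta_y-\phi_x+\phi_y)^2\Big]
$$

is maximal over real fields $\phi$ at $\phi=0$. Choose $\zeta_x=(-1)^x\sigma_x$, $\beta'=J/(4T)$, and $\phi_x=(-1)^xh/(6J)$. This gives $0\le p_I(h)-p_I\le h^2/(12J)$, so the slope again vanishes. ∎

These results translate directly to the temperature–filling plane. Define $\delta_*$ by

$$
\boxed{\ \tfrac25(3\pi^2)^{2/3}\,t\,\delta_*^{5/3}=p_I(T,J),\qquad J=\frac{4t^2}{U+V_{ex}}\ }\tag{30}
$$

and put $k_*=(3\pi^2\delta_*)^{1/3}$. The doping is monotone in the chemical potential, so Theorem 2 has two consequences at small $\delta$.

- If $\delta\ge(1+\varepsilon)\delta_*$, every chemical potential that produces this doping has $k=[1+o(1)](3\pi^2\delta)^{1/3}$. Theorem 1 applies, and the order is nearly saturated.
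- If $\varepsilon\delta_*\le\delta\le(1-\varepsilon)\delta_*$, the chemical potential is pinned at $k=[1+o(1)]k_*$. This is the phase-separated interval of the limiting equation of state.

For $J\ll t\delta^{5/3}$, the homogeneous ferromagnet thus ends at

$$
T_C\simeq\frac{2(3\pi^2)^{2/3}}{5\ln2}\,t\,\delta^{5/3}\approx5.52\,t\,\delta^{5/3}.\tag{31}
$$

This limit is independent of the interaction ratios and of $\lambda$. It gives the exact coefficient with which $T_C$ saturates when all interactions grow together. A saturation with growing $U$ was observed numerically in Ref. [5].

As $T\to0$, we have $p_I\to3J$. Inserting $U=12t$ and $V_{ex}=21t$ into Eq. (30) puts the edge of the ferromagnet at $n\approx1.76$. Reference [5] reports phase separation for $n\gtrsim1.7$. This comparison is an extrapolation, since those couplings are outside the range of the proof.

### B. Entropy analysis

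An isolated gas is characterized by its density and entropy. The free energy per site at fixed doping is $f=\sup_\mu[(u+6-\mu)\delta-p]$. Let $\delta\to0$ with $T/\delta^{5/3}$ and $J/\delta^{5/3}$ converging, the former to a positive limit. The supremum is attained within the range of Theorem 2, so

$$
f=o(\delta^{5/3})+
\begin{cases}
\frac35(3\pi^2)^{2/3}\delta^{5/3},&\delta\ge\delta_*,\\[2pt]
k_*^2\,\delta-p_I,&\delta\le\delta_*.
\end{cases}\tag{32}
$$

In a small field $h\ge0$, the first line acquires the term $-h$. The second becomes $k_*^2\delta-p_I(h)$, with $k_*$ determined by $p_F(k_*)+h=p_I(h)$.

The free energy is concave in $T$ and in $h$, so its derivatives converge wherever those of the limit exist. Let $s_I=\partial_Tp_I$ be the Ising entropy per site, at a point where this derivative exists. Using $dp_F/d(k^2)=k^3/(3\pi^2)$, we obtain the limiting entropy and magnetization per site:

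$$
s=\Big(1-\frac{\delta}{\delta_*}\Big)_+s_I,\qquad M=\min\Big\{1,\frac{\delta}{\delta_*}\Big\}.\tag{33}
$$

In $M$, the rescaled field is sent to $0^+$ after the scaling limit.

The homogeneous ferromagnet near half filling thus has vanishing entropy per site. This differs from the values up to $s_c\approx1.05$ that DMFT gives at intermediate filling [5]. In the phase-separated region, the undoped component carries the entropy. For $J\ll T$, Eq. (33) becomes $M=1-s/\ln2$. A macroscopic FM fraction is then present at every entropy per site below $\ln2$.

## V. Conclusions and Outlook

We have proved FM long-range order at $T>0$ in the doped two-orbital Hubbard model with equal hopping amplitudes and finite on-site interactions. At strong coupling near half filling, nearly saturated order extends to the boundary (30), which is asymptotically exact. In this regime, the FM phase and its boundary no longer rest on the DMFT approximation of Ref. [5], and the spin-flip term need not be dropped.

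The result has three limitations. First, $k_0$ is not estimated and will be very small. The theorems cover the interaction ratios of Ref. [5], but not its moderate absolute couplings or fillings near $n=1.5$. Second, the jumps in density and magnetization are established in the scaling limit. We have not proved an exact discontinuity at fixed $k$, or Néel order on the insulating side. Third, the isotropic point $\lambda=1$, which describes the unmodified atomic interaction, is excluded. There the gap $\Delta$ closes and domain walls can spread into slow spin rotations, so a different argument is needed.
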